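\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\RE}{Re}
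\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\Res}{Res}

\title{The optimal Sobolev threshold in the Cauchy theory\\ for 2D gravity-capillary waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article determines the regularity threshold for 2D gravity-capillary water waves in infinite depth. We prove that the Cauchy problem is locally well-posed for data of any size in $H^{s+\frac12}\times H^s$ when $s>\sqrt{31}/4\approx1.392$, with a solution map that is Lipschitz in a weaker norm. For $s<\sqrt{31}/4$ we prove that this statement is false, whichever Sobolev norm is used to compare solutions. The initial velocity may be unbounded and the initial curvature need not be square integrable. The exponent comes from a resonance: two wave trains running in opposite directions form a waveguide, which keeps a shorter wave from dispersing.
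\end{abstract}

\section{Introduction}
\subsection{The equations}
An ideal irrotational fluid of infinite depth occupies the domain $\{(x,y)\in\R^2:y<\eta(t,x)\}$. Let $\psi$ be the trace of the velocity potential on the surface and $G(\eta)$ the Dirichlet-Neumann operator. With gravity $g\ge0$ and surface tension $1$, the motion is governed by
\begin{equation}\label{ww}
\left\{\begin{aligned}
&\pa_t\eta=G(\eta)\psi,\\
&\pa_t\psi=-g\eta+\pa_x\Big(\frac{\eta_x}{\sqrt{1+\eta_x^2}}\Big)-\frac12\psi_x^2+\frac12\frac{(\eta_x\psi_x+G(\eta)\psi)^2}{1+\eta_x^2}.
\end{aligned}\right.
\end{equation}
We write $u=(\eta,\psi)$ and $\cH^s=H^{s+\frac12}(\R)\times H^s(\R)$. The scaling exponent is $s=1$. A datum in $\cH^\infty$ generates a unique solution in $\cH^\infty$, which persists as long as its $\cH^3$ norm stays bounded \cite{ABZ1,dPN1}.

\subsection{The problem}
Alazard-Burq-Zuily \cite{ABZ1} solved \eqref{ww} in $\cH^s$ for $s>\frac52$ by the energy method. Strichartz estimates were obtained in \cite{CHS,ABZ2}. With such estimates de Poyferr\'e-Nguyen \cite{dPN2} reached $s>\frac{47}{20}$, and Nguyen \cite{Ng} reached $s>\frac94$ by proving the semi-classical gain of $\frac14$ derivative for rough solutions; see also Ai \cite{Ai}. In infinite depth, Wan \cite{Wan} obtained $s>2$, for data that are small in a low H\"older norm, using cubic energy estimates in the spirit of \cite{IT1,AIT}. This is the lowest exponent that we know of in the literature.

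The system is quasilinear. Its solution map is not uniformly continuous in $\cH^s$ even for regular data \cite{Said}; see also \cite{CMSW}. The Cauchy theory therefore rests on two estimates: a bound for the solution in $\cH^s$, and a Lipschitz bound for differences in a weaker norm. A full derivative separates the known results from scaling, so one asks:

\medskip
\noindent{\bf Q:} {\it For which $s$ do these two estimates hold?}
\medskip

We answer this question up to the endpoint. The threshold is
\[
s_*=\frac{\sqrt{31}}4=1.3919\ldots
\]
Here is the origin of this number. A short wave obeys the dispersion relation $(1+\eta_x^2)^{-3/4}|\xi|^{3/2}$. Take two trains of slope $\eps$ and length $\lambda^{1/2}$, with wave numbers $\mu+k$ and $\mu$, running in opposite directions. Then $\eta_x^2$ contains a pattern of wave number $k$ which moves at the large speed $\mu^{3/2}/k$. Consider the relations
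\[
\mu^{3/2}=k\lambda^{1/2},\qquad \lambda^{3/2}\eps^2=\lambda^{-1/2}k^2,\qquad \eps^2\lambda^{1/2}=\mu^{1-2s},\qquad \lambda^{3/2}k\lambda^{1-2s}=1.
\]
The first says that the pattern travels with a packet of frequency $\lambda$, and the second that it confines the packet to a width $1/k$. The third says that the trains have unit norm in $\cH^s$. The fourth says that a confined packet of unit norm feels its own cubic nonlinearity in unit time. Together they give $16s^2=31$.

The main task is to show that nothing worse can happen. We work in arclength coordinates, as in \cite{AM,CHS}, and study only the linearized system, which is also solved by the time derivative of the solution. In Section \ref{sec:red} a good unknown and a normal form reduce it to a scalar equation
\[
(\pa_t+v\pa_x+\tfrac12v_x+i|D|^{3/2})w=F.
\]
The source is controlled by local smoothing and bilinear estimates, in the tradition of \cite{KPV,IT2}. Section \ref{sec:str} proves a Strichartz estimate for this equation. The nonresonant part of $v$ is removed by a gauge of the type used in \cite{AB,AL}. The resonant part bends the rays and creates caustics. We follow wave packets along these rays and count their overlaps, as in \cite{ST2}. In place of Tataru's partition of the time interval \cite{Ta}, we cut space-time into curved regions that contain no conjugate points. Section \ref{sec:sharp} constructs the waveguide. It combines trapping, as in the linear counterexamples of \cite{ST1}, with phase decoherence, as in \cite{CCT}.

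\subsection{Main results}
The first result is an a priori bound together with a Strichartz estimate. We denote the Zygmund spaces by $C_*^a$.

\begin{theo}\label{thm:apriori}
Let $s>s_*$, $0<\mu<\frac74-s_*$ and $R>0$. There is $T>0$ such that every $u_0\in\cH^\infty$ with $\|u_0\|_{\cH^s}\le R$ generates a solution $u\in C([0,T];\cH^\infty)$ of \eqref{ww}. For every $\sigma\ge s$,
\[
\|u\|_{L^\infty([0,T];\cH^\sigma)}+\|u\|_{L^2([0,T];C_*^{\sigma+\mu}\times C_*^{\sigma-\frac12+\mu})}\le C_{\sigma,R}\|u_0\|_{\cH^\sigma}.
\]
\end{theo}

The second result is the Cauchy theory.

\begin{theo}\label{thm:cauchy}
Let $s>s_*$ and $R>0$. There are $T,C>0$ such that smooth solutions with data in the ball of radius $R$ of $\cH^s$ satisfy
\begin{equation}\label{lip}
\|u-\tilde u\|_{L^\infty([0,T];\cH^{s-\frac32})}\le C\|u_0-\tilde u_0\|_{\cH^{s-\frac32}}.
\end{equation}
The map $u_0\mapsto u$ extends uniquely to a continuous map from this ball to $C([0,T];\cH^s)$. Its values solve \eqref{ww}, and satisfy \eqref{lip} and the estimate of Theorem \ref{thm:apriori} with $\sigma=s$.
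\end{theo}

Finally, the exponent cannot be lowered.

\begin{theo}\label{thm:sharp}
Let $1<s<s_*$ and $\sigma\in\R$. There are no $R,T,C>0$ such that all $u_0,\tilde u_0\in\cH^\infty$ in the ball of radius $R$ of $\cH^s$ generate smooth solutions on $[0,T]$ with
\[
\|u\|_{L^\infty([0,T];\cH^s)}\le C\|u_0\|_{\cH^s},\qquad
\|u-\tilde u\|_{L^\infty([0,T];\cH^\sigma)}\le C\|u_0-\tilde u_0\|_{\cH^\sigma}.
\]
\end{theo}

\begin{rema}
Since $s_*<\frac32$, the initial velocity may be unbounded and the initial curvature need not belong to $L^2$. The gain $\frac74-s_*=0.358\ldots$ should be compared with the semi-classical gain $\frac14$ and with the gain $\frac38$ of the linear equation.
\end{rema}

\begin{rema}
As in \cite{AIT,Wan}, rough solutions are unique as limits of smooth solutions. Theorem \ref{thm:sharp} does not exclude a merely continuous solution map below $s_*$. We treat neither $s=s_*$ nor the general bottoms allowed in \cite{ABZ1,Ng}.
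\end{rema}

\section{Preliminaries on dyadic analysis}
\subsection{Norms}
Let $I=[0,T]$ with $T\le1$, and $L^pL^q=L^p(I;L^q(\R))$. All functions are continuous. The letters $\lambda,\mu,\nu,k$ denote dyadic numbers $\ge1$, and $f_\lambda=P_\lambda f$ are the Littlewood-Paley pieces, $P_1$ being the low frequency cut-off. The Hilbert transform is $H=-i\sgn D$, so that $|D|=H\pa_x$. We set
\[
T_af=\sum_{\lambda\ge8}a_{\le\lambda/8}f_\lambda,\qquad T'_af=af-T_fa,
\]
and use the standard paraproduct and composition estimates \cite[Chapter 2]{BCD}. An exponent $a\pm$ stands for $a\pm\epsilon$ with some $\epsilon>0$. Fix
\[
m_*:=s_*-1<m<\rho<\tfrac25,\qquad \Lambda=\Lambda(\lambda)=\lambda^{2m_*-\frac12}.
\]
Until Section \ref{sec:str} we use only that $m_*>\frac38$.

\begin{defi}
Let $\Gamma_\lambda$ be the set of monotone Lipschitz curves $\gamma:I\to\R$ with $\frac14\lambda^{1/2}\le|\dot\gamma|\le4\lambda^{1/2}$. Set
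\[
[f]_\lambda=\sup_{\gamma\in\Gamma_\lambda}\int_I|f(t,\gamma(t))|\,dt,\qquad
[f]^*_\lambda=\Big[\sup_{|y|\le1/\Lambda}|f(t,x+y)|\Big]_\lambda,
\]
and define
\begin{align*}
\|f\|_M&=\|f\|_{L^\infty L^2}+\sup_\lambda\lambda^{\frac14}([f^2]_\lambda^*)^{\frac12},\\
\|f\|_{X_\nu}&=\|f\|_{L^\infty L^2}+\nu^{\frac14-m}\|f\|_{L^2L^\infty}+\nu^{\frac14}\sup_{\|a\|_M\le1}\|af\|_{L^2L^2}
+\sup_{|\log_2\frac\lambda\nu|\ge8}\max(\lambda,\nu)^{\frac14}[f^2]_\lambda^{\frac12},\\
\|F\|_{Y_\lambda}&=\inf\Big\{\sum_j([f_j^2]^*_\lambda)^{\frac12}\|G_j\|_{L^2L^2}:\ |F|\le\sum_j|f_jG_j|\Big\}.
\end{align*}
Finally, $\|f\|_{X^a}^2=\sum_\nu\nu^{2a}\|f_\nu\|_{X_\nu}^2$ and $\|f\|_{Z^a}=\sup_\nu\nu^a\|f_\nu\|_{L^2L^2}$.
\end{defi}

The brackets and the norms $M,X_\nu,Y_\lambda$ are monotone in $|f|$ and invariant under translations in $x$. Also $L^1L^2\subset Y_\lambda$. Bounding the kernel of $P_k$ gives
\begin{equation}\label{bern}
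[P_kf]_\lambda^*\les(1+k/\Lambda)[f]_\lambda,\qquad [(P_kf)^2]_\lambda^*\les(1+k/\Lambda)[f^2]_\lambda.
\end{equation}
If $f$ has spectrum in $\{|\xi|\les\nu\}$, then
\begin{gather}
\|f\|_{X_\nu}\les\|f\|_M+\nu^{\frac14}\|f\|_{L^2L^\infty}\les\nu^m\|f\|_{X_\nu},\label{XM}\\
\|f\|_{X_\nu}\les\|f(0)\|_{L^2}+T^{\frac12}\big(\nu^{\frac34}\|f\|_{L^\infty L^2}+\|\pa_tf\|_{L^2L^2}\big).\label{low}
\end{gather}
The first inequality in \eqref{XM} is immediate. For the second, use the $L^2L^\infty$ norm when $\lambda<2^8\nu$. Otherwise use \eqref{bern} and $\nu/\Lambda\le\nu^{3/2-2m_*}\le\nu^{2m}$. For \eqref{low}, note that $\lambda^{1/2}[f^2]_\lambda\les\|f\|^2_{L^2_xL^\infty_t}$.

\subsection{Product rules}
\begin{lemm}\label{lem:prod}
Let $\mu\le\nu$. Let $f,f'$ have frequencies $\les\nu$ and $\les\mu$, and assume $\|f\|_{X_\nu}=\|f'\|_{X_\mu}=\|G\|_{L^2L^2}=1$. Then
\begin{align}
\|ff'\|_{L^2L^2}&\les\nu^{-\frac14}\mu^m,&
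\|P_\lambda(ff')\|_{X_\lambda}&\les\nu^m\min(\lambda,\mu)^{\frac12},\label{B1}\\
\|P_\lambda(fG)\|_{Y_\lambda}&\les\max(\lambda,\nu)^{-\frac14}\min(\lambda,\nu)^m,&
\|P_\lambda(fG)\|_{L^2L^2}&\les\min(\lambda,\nu)^{\frac12}.\label{B2}
\end{align}
\end{lemm}
\begin{proof}
The first bound follows from \eqref{XM}, and the last from Bernstein's inequality. With $K=\lambda\langle\lambda x\rangle^{-2}$ we have
\[
|P_\lambda(fG)|\les(K*|f|^2)^{\frac12}(K*|G|^2)^{\frac12}.
\]
Taking $G=f'$, the last factor is $O(\min(\lambda,\mu)^{1/2})$, and \eqref{XM} gives the second bound. The third follows from \eqref{XM} if $\nu<2^8\lambda$. If $\nu\ge2^8\lambda$, it follows from $[K*|f|^2]_\lambda^*\les(\lambda/\Lambda)\nu^{-1/2}\le\lambda^{2m}\nu^{-1/2}$.
\end{proof}

Let $r\ge\rho$. In a multilinear expression, $\lambda$ denotes the output frequency and $\nu_1\ge\nu_2\ge\dots$ the input frequencies. The factor of highest frequency is always measured with the index $r$, and the others with the index $\rho$. We say that the expression has \emph{size} $A$ on a dyadic block if it is a superposition of products of translates of its arguments, against a measure of mass $\les A$.

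\begin{defi}
A function $F$ is \emph{negligible} if $\|F_\lambda\|_{Y_\lambda}+\lambda^{-3/4}\|F_\lambda\|_{L^2L^2}\les\lambda^{-r-}$.
\end{defi}

\begin{lemm}\label{lem:rules}
For arguments in $X^r$ the following hold.
\begin{enumerate}
\item[(i)] A product of two of them lies in $Z^{r+\frac14}\cap X^{r-\frac12+}$.
\item[(ii)] A bilinear term of size $\min(\lambda,\nu_2)$ lies in $Z^{r-\frac34+}$. Its part $\nu_2\le\lambda^{1/8}$ is negligible.
\item[(iii)] A trilinear term of size $(\nu_1\nu_2/\lambda)^{1/2}$ is negligible.
\item[(iv)] A bilinear term of size $\lambda^{-1/2}$ in $f\in X^r$ and $G\in Z^{r-\frac34}$ is negligible if $G\in Z^{r-\frac34+}$, or if it involves only frequencies $\ge\lambda^{1/8}$ of $f$.
\end{enumerate}
\end{lemm}
\begin{proof}
Parts (i) and (ii) follow by summing \eqref{B1}. For (iii), apply \eqref{B1} to the first and third factors, then \eqref{B2}. The $Y_\lambda$ norm of a block is at most
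\[
(\nu_1\nu_2/\lambda)^{\frac12}\,\nu_1^{-\frac14-r}\nu_3^{m-\rho}\,\nu_2^{-\rho}\max(\lambda,\nu_2)^{-\frac14}\min(\lambda,\nu_2)^m.
\]
Either $\nu_1\sim\lambda$ or $\nu_1\sim\nu_2\gg\lambda$, so the sum is $O(\lambda^{m-\rho-r})$. For (iv), let $\nu$ be the frequency of $f$. By \eqref{B2} the $Y_\lambda$ norm is at most $\lambda^{-r}\nu^{m-\rho}$ if $\nu\les\lambda$, and $\lambda^{m-1/2}\nu^{1/2-\rho-r}$ if $\nu\gg\lambda$. Either assumption gives the required gain. The $L^2L^2$ bounds follow in the same way from the second half of \eqref{B2}; the high-high sums converge because $r+\rho>\frac34$.
\end{proof}

\subsection{An energy estimate}
Fix a small absolute constant $\epsilon_0$. A smooth function $w$ is a \emph{narrow wave} at frequency $\lambda$ if its spectrum lies in $\{|\xi-\xi_0|\le\epsilon_0\lambda\}$ for some $\xi_0$ with $\lambda/2\le|\xi_0|\le2\lambda$. Put $c_0=\frac32|\xi_0|^{1/2}\sgn\xi_0$.

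A \emph{weight} is a Lipschitz function $\Psi:I\times\R\to[0,1]$ which is nondecreasing along the curves of $\Gamma_\lambda$ that move in the direction of $c_0$. Every weight satisfies
\begin{equation}\label{weight}
|\Psi_t|+\lambda^{\frac12}|\Psi_x|\les\Psi_t+c_0\Psi_x.
\end{equation}
For a bounded Lipschitz function $f\ge0$, let $\Psi_f(t,x)$ be the supremum of $\int_0^tf(t',\gamma(t'))\,dt'$ over those curves with $\gamma(t)=x$. Then $\Psi_f/[f]_\lambda$ is a weight, and along each such curve $\Psi_f$ increases at a rate at least $f$.

\begin{lemm}\label{lem:energy}
Let $v$ be real with $|v|\le\epsilon_0\lambda^{1/2}$, and let the narrow wave $w$ solve $w_t+vw_x+\frac12v_xw+i|D|^{3/2}w=F$. Put $\cN=\|w(0)\|_{L^2}^2+\|F\|_{Y_\lambda}^2$. Then for every weight $\Psi$ and every $f$,
\begin{equation}\label{energy}
\iint(\Psi_t+c_0\Psi_x)|w|^2\le C\cN,\qquad\iint|f||w|^2\le C[f]_\lambda\cN.
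\end{equation}
All terms of $\|w\|_{X_\lambda}$ other than the $L^2L^\infty$ term are at most $C\cN^{1/2}$. The constant $C$ is absolute.
\end{lemm}
\begin{proof}
Let $\cN'$ be the sum of $\|w\|^2_{L^\infty L^2}$ and the supremum over $\Psi$ of the first integral. It is finite, by integration by parts. Using $\Psi_f$ and monotone convergence, the second integral is at most $[f]_\lambda\cN'$. In particular $\|F\bar w\|_{L^1}\le\|F\|_{Y_\lambda}\cN'^{1/2}$. Next,
\[
\pa_t|w|^2+\pa_x(v|w|^2+j)=2\RE F\bar w,
\]
where $j$ is the sesquilinear form in $w$ with symbol $(|\xi|^{3/2}-|\xi'|^{3/2})/(\xi-\xi')$. Since $w$ is narrow, $|j-c_0|w|^2|\les\epsilon_0\lambda^{1/2}K*|w|^2$ with $\|K\|_{L^1}=1$. Integrate the identity against $1$ and against $\Psi$, and use \eqref{weight}. As translates of weights are weights, we get
\[
\cN'\les\|w(0)\|^2_{L^2}+\|F\|_{Y_\lambda}\cN'^{\frac12}+\epsilon_0\cN'.
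\]
This proves \eqref{energy}, and bounds the first and third terms of the $X_\lambda$ norm. If $\gamma\in\Gamma_\nu$ and $|\log_2(\nu/\lambda)|\ge8$, a smoothed indicator function of one of the two sides of $\gamma$ is a weight. As $|\dot\gamma-c_0|\gtrsim\max(\lambda,\nu)^{1/2}$, this bounds the fourth term.
\end{proof}

\section{Reduction in arclength coordinates}\label{sec:red}
\subsection{The linearized system}
Consider a smooth solution. In Sections \ref{sec:red}--\ref{sec:proof}, $x$ denotes arclength, normalized to agree with the horizontal coordinate at $-\infty$. The surface is $z(t,x)\in\mathbf C$, with tangent $\mathbf t=z_x=e^{i\theta}$, normal $\mathbf n=i\mathbf t$, curvature $\kappa=\theta_x$ and height $\tilde\eta=\IM z$. Let $\phi$ be the trace of the potential, and let $N$ map a trace to the normal derivative of its harmonic extension. The fluid velocity is $V\mathbf t+U\mathbf n$, with $V=\phi_x$ and $U=N\phi$. Writing $z_t=W\mathbf t+U\mathbf n$ and $\pa_x^{-1}=\int_{-\infty}^x$, the system becomes
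\begin{equation}\label{arc}
\theta_t=W\kappa+U_x,\qquad\phi_t=WV+\kappa+\tfrac12(U^2-V^2)-g\tilde\eta,\qquad W=\pa_x^{-1}(\kappa U).
\end{equation}
Set $v=V-W$. For a family of solutions depending on a parameter $\alpha$, let
\[
\zeta=\pa_\alpha z\cdot\mathbf n,\qquad p=\pa_\alpha\phi-(\pa_\alpha z\cdot\mathbf t)V.
\]

\begin{lemm}
With $q=\kappa^2-(UV)_x+\kappa(U^2-V^2)-g\cos\theta$, we have
\begin{equation}\label{lin}
\zeta_t+(v\zeta)_x=N(p-U\zeta),\qquad p_t+vp_x=\zeta_{xx}+UN(p-U\zeta)+q\zeta.
\end{equation}
One solution of \eqref{lin} is
\begin{equation}\label{dt}
\zeta=U,\qquad p=\kappa+\tfrac12(U^2-V^2)-g\tilde\eta.
\end{equation}
\end{lemm}
\begin{proof}
Let $d=\pa_t-W\pa_x$ and $d'=\pa_\alpha-(\pa_\alpha z\cdot\mathbf t)\pa_x$, so that $dz=U\mathbf n$ and $d'z=\zeta\mathbf n$. Then $d\zeta=d'U$ and $[d',d]=(\zeta U_x-U\zeta_x)\pa_x$. Moreover
\[
d'\kappa=\zeta_{xx}+\kappa^2\zeta,\qquad d'V=p_x+\kappa V\zeta,\qquad d'\tilde\eta=\zeta\cos\theta.
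\]
The $\alpha$-derivative of the potential is harmonic, with trace $p-U\zeta$. This gives the shape derivative formula $d'U=N(p-U\zeta)-(V\zeta)_x+\kappa U\zeta$ (cf.\ \cite{La}), which is the first equation. Applying $d'$ to the equation for $d\phi$ gives the second. Time translation gives \eqref{dt}.
\end{proof}

\begin{nota}
We set
\begin{gather*}
\cM_r=\|\theta\|_{X^{r+\frac12}}+\|\phi\|_{X^{r+1}}+\|U\|_{X^r}+\|\tilde\eta\|_{L^\infty L^2},\qquad\cM=\cM_\rho+\|1/\cos\theta\|_{L^\infty},\\
\mathcal Z_r=\|\zeta\|_{X^r}+\|p\|_{X^{r-\frac12}},\qquad\mathcal K_r=\mathcal Z_r+\cM_r\mathcal Z_\rho.
\end{gather*}
Implicit constants now have the form $\cF(\cM)$ with $\cF$ nondecreasing. A bound involving $r$ carries in addition the factor $\cM_r$, or the factor $\mathcal K_r$ if the expression is linear in $(\zeta,p)$. Sizes are computed with respect to the arguments $U$, $V$, $\langle D\rangle^{1/2}\theta$, $\zeta$, $\langle D\rangle^{-1/2}p$, which all lie in $X^r$. Interactions in which every frequency is $O(1)$ are trivially negligible and will be omitted.
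\end{nota}

\subsection{The Dirichlet-Neumann operator and the tangential velocity}
Let $\tau$ be the real function, vanishing at infinity, such that $\tau-i\theta$ extends holomorphically to the fluid. Then $\tau_x=-N\theta$, and $e^{\tau-i\theta}$ is the derivative of a conformal map of the fluid onto the lower half-plane. On a Lipschitz graph, harmonic conjugation is bounded on $L^2$ and on $H^1$, by the Rellich identities $\int F^2dz=\int(F')^2dz=0$ for holomorphic $F$. Since $\rho+\frac12<1$, interpolation gives
\[
\|\tau\|_{L^\infty C^\rho}\les\|\tau\|_{L^\infty H^{\rho+\frac12}}\les1.
\]
Put $R=N-|D|$. The following lemma is proved in the Appendix.

\begin{lemm}\label{lem:DN}
We have $R=R_1(\tau)+\sum_\nu R_{2,\nu}$. The bilinear multiplier $R_1(\tau)f$ has symbol $\frac{2|\xi||\xi'|}{|\xi|+|\xi'|}\mathbf 1_{\xi\xi'<0}$, where $\xi$ is the output frequency and $\xi'$ that of $f$. The block $P_\lambda R_1(\tau_\nu)f_\mu$ has size $\min(\lambda,\mu)$, and vanishes unless $\nu\sim\max(\lambda,\mu)$. For $0<\beta<1$ and every $j$,
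\[
\|P_\lambda R_{2,\nu}f_\mu\|_E\les\|\tau\|_{C^\beta}\min(\lambda,\mu,\nu)^{1-\beta}\Big(\frac{\nu}{\max(\lambda,\mu,\nu)}\Big)^j\|\tau_\nu\|_E\|f_\mu\|_{L^\infty}.
\]
The same holds with the norms of $\tau_\nu$ and $f_\mu$ exchanged. Here $E$ is $L^2$ at a fixed time, or $E$ is one of $L^\infty L^2$, $L^2L^\infty$, $M$, and then the other norms are taken uniformly in time.
\end{lemm}

\begin{coro}\label{cor:DN}
\begin{enumerate}
\item[(a)] $P_{>1}(U-HV)\in X^{r+}$.
\item[(b)] If $f\in X^{r-\frac12}$, then $Rf\in Z^{r-\frac34+}$, and $Rf+R_1(H\theta)f$ is negligible.
\item[(c)] $U-HV+T_V\theta+T_UH\theta\in Z^{r+\frac34+}$.
\end{enumerate}
\end{coro}
\begin{proof}
Let $E$ be $L^\infty L^2$, $L^2L^\infty$ or $M$. Then $\|\theta_\lambda\|_E\les\lambda^{-a}$ with $a=r+\frac12$, $r+\frac34-m$ or $r+\frac12-m$ respectively. We claim that $\tau_\lambda$ obeys the same bound for $\lambda\ge2$. Apply Lemma \ref{lem:DN} with $\beta=\rho$ to the identity $\tau_x=-|D|\theta-R\theta$. Put $\theta$ in $E$ when $\nu\le\nu_0$, and $\tau_\nu$ in $E$ when $\nu>\nu_0$. This gives
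\[
\|\tau_\lambda\|_E\les C(\nu_0)\lambda^{-a}+\lambda^{-\rho}\sum_{\nu>\nu_0}\min(1,\nu/\lambda)^j\|\tau_\nu\|_E.
\]
For large $\nu_0$ the sum can be absorbed, which proves the claim. In particular
\[
\mathcal A(t)=1+\|(U,V)(t)\|_{C^{\frac14+}}+\|(\theta,\tau)(t)\|_{C^{\frac34+}}
\]
is bounded in $L^2(I)$.

(a) We have $U-HV=R\phi$ and $\|\phi_\mu\|_{L^\infty}\les\mu^{-\rho-1/2}$. Use the lemma with $E=M$ and $E=L^2L^\infty$, putting $\phi$ in $E$ only when $\nu=1$. By \eqref{XM}, $\|P_\lambda R\phi\|_{X_\lambda}\les\lambda^{m-\rho-r}$.

(b) At a fixed time, the lemma gives
\begin{equation}\label{Rfixed}
\|P_\lambda Rf\|_{L^2}\les\lambda^{\frac12-a-r}\|f\|_{C_*^a},\qquad-\tfrac14\le a<1,\quad a\ne0,
\end{equation}
and the same bound for $R_1(H\theta)f$. Since $f\in L^2C_*^{-\frac14+}$, both lie in $Z^{r-\frac34+}$. Taking $f=\theta$ in \eqref{Rfixed} shows that $\tau+H\theta\in Z^{r+\frac54+}$. Hence $R_1(\tau+H\theta)f\in L^1H^{r+}$. Finally, the lemma with $\beta=\frac34+$ bounds $\sum_\nu R_{2,\nu}f$ in $H^{r+}$ by $\mathcal A\|f\|_{C_*^{-1/4+}}$, which is integrable in time.

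(c) The function $e^{-\tau}(V-iU)$ is the complex velocity divided by $e^{\tau-i\theta}$, so it is holomorphic. Thus $\pa_x(e^{-\tau}U)=N(e^{-\tau}V)$. By \eqref{Rfixed} with $a=\frac14+$,
\[
e^{-\tau}U-H(e^{-\tau}V)\in Z^{r+\frac34+}.
\]
By Bony's paralinearization, $e^{-\tau}-1+T_{e^{-\tau}}\tau\in L^\infty H^{r+\frac12+\rho-}$. For $f\in\{U,V\}$ the paraproduct calculus then gives $e^{-\tau}f=T_{e^{-\tau}}(f-T_f\tau)$, with an error $O(\mathcal A)$ in $H^{r+\frac34+}$. Now $H$ commutes with paraproducts, and $T_{e^\tau}T_{e^{-\tau}}-1$ gains $\frac34+$ derivatives with norm $O(\mathcal A)$. Therefore $U-T_U\tau-H(V-T_V\tau)\in Z^{r+\frac34+}$. It remains to replace $\tau$ by $-H\theta$.
\end{proof}

Write $W=W_1+W'$, where $W_1=P_1W$. The function $W_1$ need not decay. It is bounded with all its $x$-derivatives, because $P_1(\kappa U)\in L^\infty L^1$.

\begin{lemm}\label{lem:W}
We have $W'-T_U\theta\in Z^{r+\frac34+}$. If $J=k^{-1}P_k(\kappa_{\mu_1}U_{\mu_2})$ and $\mu=\max(\mu_1,\mu_2)$, then
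\begin{equation}\label{Wpiece}
\|J\|_{L^\infty}\les\mu^{\frac12-2\rho},\qquad\|J\|_M\les\mu^{\frac34-2\rho}.
\end{equation}
In particular $v'=V-W'$ satisfies $\|v'_k\|_M\les k^{0-}$.
\end{lemm}
\begin{proof}
By \eqref{B1}, $\kappa U-\pa_xT_U\theta=T'_\kappa U-T_{U_x}\theta$ lies in $Z^{r-\frac14+}$. The bounds for $J$ in $L^\infty$ and $L^\infty L^2$ follow from Bernstein's inequality. If $k\sim\mu$, put the higher factor in $M$ and the other in $L^\infty$, to get $\|J\|_M\les\mu^{-\rho}$. Now let $\mu_1\sim\mu_2$. For $\lambda\les\mu$, bound $[J^2]^*_\lambda$ by $\|J\|^2_{L^\infty}$. For $\lambda\gg\mu$, bound it by $\|J\|_{L^\infty}[J]_\lambda^*$, and note that $[J]^*_\lambda\les\lambda^{-1/2}\mu^{1/2-2\rho}$ by \eqref{bern}.
\end{proof}

\subsection{Paralinearization}
A bilinear Fourier multiplier is \emph{admissible} if it has size $\min(\lambda,\nu_2)$, and if its symbol satisfies the corresponding derivative bounds on the blocks where $\lambda,\nu_2\gg1$. Set
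\[
\cD=\pa_t+T_v\pa_x,\qquad\cD_0=\pa_t-W_1\pa_x,\qquad p^\sharp=p-T_U\zeta+T_\zeta T_V\theta.
\]
The first correction in $p^\sharp$ is the usual good unknown \cite{ABZ1}. The second removes cubic terms of order $\frac12$, which are not small for large data. We write $F\equiv F'$ if $F-F'$ is a sum of admissible and negligible terms. We write $F\cong F'$ if the same is true of $\langle D\rangle^{-1/2}(F-F')$.

\begin{prop}\label{prop:para}
We have $\cD\zeta\equiv|D|p^\sharp$ and $\cD p^\sharp\cong\zeta_{xx}$. Moreover, at frequencies $\ge2$, each of $U$, $V$, $|D|^{1/2}\theta$, $\zeta$, $|D|^{-1/2}p$ is a sum $f^++f^-$ with
\begin{equation}\label{free}
f^\pm\in X^r,\qquad(\cD_0\pm i|D|^{\frac32})f^\pm\in Z^{r-\frac34}.
\end{equation}
\end{prop}
\begin{proof}
Put $E=U-HV$ and $\varphi=p-U\zeta\in X^{r-\frac12}$. The labels (i)--(iv) refer to Lemma \ref{lem:rules}.

{\bf Step 1.} The first equation of \eqref{lin} reads
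\[
\cD\zeta=|D|(p-T_U\zeta)-T_{V_x}\zeta+T_{\kappa U}\zeta-\pa_x(T'_\zeta V+HT'_\zeta HV)+\pa_x(T'_\zeta W-HT'_\zeta E)+R\varphi.
\]
The term $T_{V_x}\zeta$ is admissible, and $T_{\kappa U}\zeta$ is negligible by (iii). The next term vanishes unless the frequencies of $V$ and of the output have opposite signs. In that case $\lambda\les\nu_2$, so it is admissible. In $R\varphi$ we use Corollary \ref{cor:DN}(b). The term $R_1(H\theta)p$ is admissible, and $R_1(H\theta)(U\zeta)$ has size $\nu_2^{1/2}$, so it is negligible.

In the remaining term insert Lemma \ref{lem:W} and Corollary \ref{cor:DN}(c). The remainders in $Z^{r+\frac34+}$ contribute negligibly by (iv). What is left is trilinear of size $\lambda\nu_1^{-1/2}$, so by (iii) only the blocks $\nu_2\ll\nu_1$ matter. These give
\[
\pa_xT_\zeta(T_U\theta+T_VH\theta-T_U\theta)=|D|T_\zeta T_V\theta.
\]
Hence $\cD\zeta\equiv|D|p^\sharp$. By (i), (ii) and Lemma \ref{lem:W}, we also obtain
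\begin{equation}\label{first}
\cD\zeta-|D|(p-T_U\zeta)\in Z^{r-\frac34+},\qquad\cD_0\zeta-|D|p\in Z^{r-\frac34}.
\end{equation}
Apply this to the solution \eqref{dt}, and use \eqref{arc} with $W'\in M\cap Z^{r+\frac34}$. We find
\begin{equation}\label{firstbg}
\cD_0U-|D|\kappa\in Z^{r-\frac34},\qquad\cD_0V-\kappa_x\in Z^{r-\frac34},\qquad\cD_0\theta-U_x\in Z^{r-\frac14}.
\end{equation}

{\bf Step 2.} The second equation reads
\begin{align*}
\cD p={}&\zeta_{xx}+T_U|D|p+(T'_{|D|p}HV-T'_{p_x}V)+(T'_{p_x}W+T'_{|D|p}E)\\
&-U|D|(U\zeta)+UR\varphi+q\zeta.
\end{align*}
We divide each term by $\lambda^{1/2}$. The first bracket vanishes unless the two input frequencies have the same sign. It then has size $\nu_2^{3/2}\nu_1^{-1/2}$, and is admissible. The second bracket is negligible by (iii) and (iv), after the substitution of Step 1, because the derivative falls on the lower frequency. The term $UR\varphi$ is negligible by (iv). The terms $\kappa^2\zeta$ and $\kappa(U^2-V^2)\zeta$ are negligible by (i) and (iii), and $g\zeta\cos\theta\in L^\infty H^r$. By (iii) again,
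\[
U|D|(U\zeta)+(UV)_x\zeta\cong T_UT_U|D|\zeta+T_\zeta T_U(|D|U+V_x)+T_\zeta T_VU_x.
\]
Since $|D|U+V_x=|D|E$, Corollary \ref{cor:DN}(a) and Lemma \ref{lem:prod} allow us to drop the middle term. Thus
\begin{equation}\label{second}
\cD p\cong\zeta_{xx}+T_U|D|(p-T_U\zeta)-T_\zeta T_VU_x.
\end{equation}
In particular $\cD_0p-\zeta_{xx}\in Z^{r-\frac54}$. Together with \eqref{first}, this gives \eqref{free} for $\zeta\pm i|D|^{-1/2}p$. By \eqref{firstbg} and $E\in Z^{r+\frac34}$, the pairs $(U,\kappa)$ and $(V,-H\kappa)$ satisfy the same two relations as $(\zeta,p)$. This proves the last assertion.

{\bf Step 3.} For $f,f'\in X^r$ we have
\[
\cD(T_ff')\cong T_f\cD f'+T_{\cD_0f}f'.
\]
Indeed, the commutators with $W_1\pa_x$ obey the same bounds as $T_ff'$. The term $[T_{v'}\pa_x,T_f]f'$ has size $\nu_2$, and we put $v'$ and $f$ in $M$. Hence, by \eqref{first}, \eqref{firstbg} and (iv),
\[
\cD(T_U\zeta)\cong T_U|D|(p-T_U\zeta)+T_{|D|\kappa}\zeta\cong T_U|D|(p-T_U\zeta).
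\]
Next, \eqref{B1} and \eqref{firstbg} give $T_V\theta\in X^{r+}$ and $\cD(T_V\theta)-T_VU_x\in Z^{r-\frac34+}$. So (iv) and (iii) yield
\[
\cD(T_\zeta T_V\theta)\cong T_\zeta T_VU_x+T_{|D|p}T_V\theta\cong T_\zeta T_VU_x.
\]
These two expressions cancel the last two terms of \eqref{second}.
\end{proof}

\subsection{The normal form}
Fix a dyadic constant $c\le\min(2^{-30},\epsilon_0/8)$. Given $\lambda$, write $f_<=P_<f=P_{\le c\lambda}f$ and
\[
L=\pa_t+v_<\pa_x+\tfrac12(\pa_xv_<)+i|D|^{\frac32}.
\]
Split $P_\lambda$ smoothly into a bounded number of multipliers $P$, each supported in an interval of length $\epsilon_0\lambda/2$.

\begin{prop}\label{prop:nf}
For large $\lambda$ and each $P$ there is a narrow wave $w$ with
\[
\|w-P(\zeta+i|D|^{-\frac12}p)\|_{X_\lambda}+\|Lw\|_{Y_\lambda}\les\lambda^{-r-}.
\]
\end{prop}
\begin{proof}
Let $w_0=P(\zeta+i|D|^{-1/2}p^\sharp)$. By \eqref{B1}, $|D|^{-1/2}(p^\sharp-p)\in X^{r+}\cap Z^{r+\frac34}$. Commuting the multipliers with $T_v\pa_x$, and passing from $\cD$ to $L$, produces bilinear terms of size $1$ in $v_x$ and in $\zeta$ or $|D|^{-1/2}p^\sharp$. In them $v_x=V_x-\kappa U$ has frequency $\les\lambda$. They are admissible or negligible, as in Step 1 above. The contribution of $p^\sharp-p$ is negligible by \eqref{B2} and Lemma \ref{lem:rules}(iii). By Proposition \ref{prop:para} and Lemma \ref{lem:rules}(ii), $Lw_0$ is therefore, up to negligible terms, a sum of admissible terms with $\nu_2>\lambda^{1/8}$ whose arguments satisfy \eqref{free}.

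There are no three-wave resonances: for every choice of signs,
\begin{equation}\label{nonres}
\big||\xi_1+\xi_2|^{\frac32}\pm|\xi_1|^{\frac32}\pm|\xi_2|^{\frac32}\big|\gtrsim\min(\lambda,\nu_2)\,\nu_1^{\frac12}.
\end{equation}
Divide each symbol by $i$ times its resonance function. This defines a bilinear term $B$ of size $\nu_1^{-1/2}$, and we set $w=w_0-B$. By \eqref{B1},
\[
\|B\|_{X_\lambda}\les\lambda^{-r-},\qquad\|B\|_{L^2L^2}\les\lambda^{-r-\frac34-}.
\]
The admissible terms cancel in $Lw$, and three kinds of errors remain.
\begin{itemize}
\item The terms in which an argument of $B$ is replaced by its source in \eqref{free} are negligible by Lemma \ref{lem:rules}(iv).
\item The terms $v'_<B_x$ and $(\pa_xv_<)B$ are $O(\lambda^{3/4}\|B\|_{L^2L^2})$ in $Y_\lambda$, by Lemma \ref{lem:W}.
\item The failure of the Leibniz rule for $W_1\pa_x$ is bounded by a bilinear term of size $\nu_1^{1/2}/\lambda$. It is $O(\lambda^{-r-3/4})$ in $L^2L^2$.\qedhere
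\end{itemize}
\end{proof}

\section{The Strichartz estimate}\label{sec:str}
\begin{theo}\label{thm:str}
Let $\lambda\ge\lambda_0(\cM)$, let $w$ be a narrow wave at frequency $\lambda$, and put $\cN=\|w(0)\|_{L^2}^2+\|Lw\|_{Y_\lambda}^2$. Then
\[
\|w\|_{L^2L^\infty}\les\lambda^{m_*-\frac14}(\log\lambda)\,\cN^{\frac12}.
\]
Consequently $\|w\|_{X_\lambda}\le C\cN^{1/2}$ with an absolute constant $C$.
\end{theo}

The consequence follows from Lemma \ref{lem:energy} and $m>m_*$, after increasing $\lambda_0$. We take $\xi_0>0$, the other case being symmetric, and drop the index $\lambda$ from the brackets. Set
\[
n=\Lambda^2\lambda^{-\frac12},\qquad\mu_0=(\Lambda\lambda^{\frac12})^{\frac23}.
\]
The value of $s_*$ enters through the relation $m_*^2+2m_*=\frac{15}{16}$, which gives
\begin{equation}\label{exp}
n^2\mu_0^{2m_*-\frac12}=\Lambda,\qquad\mu_0^{2-2m_*}=n\Lambda^2,\qquad\lambda^{\frac14}\Lambda^{-\frac14-m_*}=n.
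\end{equation}
Let $\omega(\xi)$ be a smooth truncation of $\xi^{3/2}$ at scale $\lambda$, exact on $[\lambda/8,8\lambda]$. Below, $\xi\in[\lambda/4,4\lambda]$. A bound for a function $f(t,x,\xi)$ always means a bound for $\sup_\xi|(\lambda\pa_\xi)^jf|$, for each $j$.

\subsection{Construction of the phase}
\begin{prop}\label{prop:phase}
There are a real function $b(t,x)$ and a complex function $S(t,x,\xi)$ with
\begin{gather}
|b|\les1,\qquad[b_x]^*\les\lambda^{-\frac12},\qquad[b_{xx}]^*\les n^2\lambda^{-\frac12},\qquad[(v_<-b)^2]^*\les\lambda^{-\frac12},\label{b}\\
|\IM S|\les1,\qquad|S_x|\les\lambda^{1-\rho},\qquad[S_x^2]^*\les\lambda^{\frac12},\label{S}
\end{gather}
such that
\[
\cE:=\cD_0S+i\big(\omega(\xi+D)-\omega(\xi)\big)S+\xi(v_<-b)-\tfrac i2\pa_xv_<=\cE_1+\cE_2+\cE_3,
\]
where $\cE_2$ is real and
\[
[\cE_1]^*\les n,\qquad[\pa_x\cE_2]\les n\Lambda,\qquad\|\cE_3\|_{L^2L^2}\les\Lambda^{-\frac12}.
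\]
\end{prop}
\begin{proof}
We say that a term has type $j$ if it satisfies the bound required of $\cE_j$. We use constantly that $[ff']^*\le\lambda^{-1/2}\|f\|_M\|f'\|_M$. Dyadic sums converge because $\rho>m$.

{\bf Step 1. Splitting of $W_<$.} Let $\Pi$ be the sum of the $P_\mu$ with $|\log_2(\mu/\lambda)|\le20$. Then $W_<$ is the sum of $W_{IV}=\pa_x^{-1}P_<(\Pi\kappa\,\Pi U)$ and of terms $\pa_x^{-1}P_k(\kappa_{\mu_1}U_{\mu_2})$ with $k\le c\lambda$ and $|\log_2(\mu_i/\lambda)|\ge15$. Let $\mu=\max(\mu_1,\mu_2)$. Call such a term balanced if $|\log_2(\mu_1/\mu_2)|\le4$. A balanced term satisfies
\begin{equation}\label{ray}
[P_k(\kappa_{\mu_1}U_{\mu_2})]\les\lambda^{-\frac12}\mu^{\frac12-2\rho},
\end{equation}
while an unbalanced one has $k\sim\mu$. We form three groups:
\begin{itemize}
\item $W_I$ contains the balanced terms with $k\le n^2\min(\mu,\mu_0)^{2m_*-1/2}$;
\item $W_{II}$ contains the balanced terms with $\mu>\mu_0$ and $k>\Lambda$;
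\item $W_{III}$ contains the unbalanced terms, and the balanced terms with $\mu\le\mu_0$ and $k>n^2\mu^{2m_*-1/2}$.
\end{itemize}
Set $b=-W_I$. In $W_I$ we have $k\le\Lambda$, so \eqref{Wpiece}, \eqref{ray} and \eqref{bern} give the first three bounds in \eqref{b}. The fourth follows from \eqref{Wpiece} and $|W_{IV}|\les\lambda^{-1/4}$. By \eqref{bern}, \eqref{ray} and \eqref{exp},
\[
[\xi W_{II}]^*\les\lambda^{\frac12}\Lambda^{-1}\mu_0^{\frac12-2m_*}=n,
\]
so $\xi W_{II}$ has type 1.

{\bf Step 2. The group $W_{III}$.} Let $\Phi=\pa_x^{-1}W_{III}$. We claim that $\xi^{1/2}\cD_0\Phi$ is a sum of terms of types 1 and 2. By \eqref{firstbg}, differentiating a factor of frequency $\mu_i$ in time produces two contributions. The first costs $\mu_i^{3/2}$. The terms containing $W_1$ cost only $\mu$, and we count them with it. The second replaces the normalized factor by a source $F$ with $\|F\|_{L^2L^2}\les\mu_i^{3/4-\rho}$.

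Consider the first contribution. For unbalanced terms it is $\lambda^{1/2}$ times a bilinear term of size $1$, so it has type 1. For balanced terms, the bracket of its derivative is at most $k^{-1}\mu^{2-2\rho}$. The sum is $\les\Lambda^{-1}\mu_0^{2-2m_*}=n\Lambda$, which is type 2.

For the second contribution, use $[P_k(Ff)]\les k^{1/2}\|F\|_{L^2L^2}[f^2]^{1/2}$. For balanced terms, the bracket of the derivative is at most $\lambda^{1/4}k^{-1/2}\mu^{5/4-2\rho}$. The sum is $\les\lambda^{1/4}\Lambda^{-1/2}\mu_0^{5/4-2m_*}=n\Lambda$. For unbalanced terms it is at most $\lambda^{1/4}\mu^{3/4-\rho}$, and the sum over $\mu\le\Lambda$ is $\les n\Lambda$ by \eqref{exp}. For unbalanced terms with $\mu>\Lambda$, put $F$ in $L^2L^\infty$ and the other factor in $M$. The starred bracket of the term itself is then at most $\lambda^{1/4}\mu^{-1/4-\rho}$, and the sum is $\les n$.

{\bf Step 3. The group $W_{IV}$.} Let $e=\frac12(\Pi\theta)^2$, $\beta=\pa_x^{-1}P_<e$ and $G=\Pi(W\kappa)-W_<\Pi\kappa$. The equation for $\theta$ gives
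\[
W_{IV}+\cD_0\beta=P_<(\Pi\theta\,\Pi U+W_<e)-W_1P_<e+\pa_x^{-1}P_<(G\,\Pi\theta-e\,\pa_xW_<).
\]
After multiplication by $\xi$, the first two terms have type 1. We have $\|W_k\|_{L^\infty}\les k^{1/2-2\rho}$ and $\|\kappa_\nu\|_{L^2L^\infty}\les\nu^{1/4}$. Hence $\|G\|_{L^2L^\infty}\les\lambda^{3/4-2\rho}$, the low frequencies of $W$ entering through a commutator. Since $\|\Pi\theta\|_{L^2L^\infty}\les\lambda^{-3/4}$,
\[
\lambda\|G\,\Pi\theta-e\,\pa_xW_<\|_{L^1L^\infty}\les\lambda^{1-2\rho}\le\Lambda.
\]
So $\xi$ times the last term has type 2.

{\bf Step 4. The phase.} Define the real function
\[
S_0=-\tfrac23\xi^{\frac12}(\phi_<-\Phi)+\tfrac49\theta_<-\xi\beta.
\]
It satisfies \eqref{S}. Write $i(\omega(\xi+D)-\omega(\xi))=\frac32\xi^{1/2}\pa_x+\Delta$. On frequencies $\les c\lambda$, the operator $\Delta$ is $\lambda^{-1/2}\pa_x^2$ composed with an integrable kernel. Insert $S_0$ in $\cE$ and use \eqref{arc}. The terms $\xi(V_<-W_{III})$ and $\frac23\xi^{1/2}\kappa_<$ cancel. Up to commutators of $P_<$ with $W_1\pa_x$, which are bounded functions, we are left with
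\begin{align*}
&-\xi W_{II}+\tfrac23\xi^{\frac12}\cD_0\Phi-\xi(W_{IV}+\cD_0\beta)\\
&-\tfrac23\xi^{\frac12}P_<\big(W'V+\tfrac12U^2-\tfrac12V^2\big)-\tfrac32\xi^{\frac32}\beta_x+\Delta\big(\tfrac23\xi^{\frac12}\Phi-\xi\beta\big)\\
&+\tfrac i2P_<(\kappa U)+\tfrac49P_<(W'\kappa)+\tfrac23g\xi^{\frac12}\tilde\eta_<\\
&+\tfrac49\pa_xU_<-\tfrac i2\pa_xV_<+\Delta\big(\tfrac49\theta_<-\tfrac23\xi^{\frac12}\phi_<\big).
\end{align*}
The first line was treated in Steps 1--3. The second has type 1, by the $M$ bounds. The same is true of the two products on the third line, as far as input frequencies $\les\lambda$ are concerned. For input frequencies $\nu\gg\lambda$, the first product has starred bracket $\les(\lambda/\Lambda)\nu^{-2\rho}$, and is of type 1. The second is $O(\lambda^{1/2}\nu^{-1/4-2\rho})$ in $L^2L^2$, and is of type 3. The gravity term has type 2, because $\lambda^{1/2}[\sin\theta]\les\lambda^{1/4}$.

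The last line is linear, of order one in the normalized unknowns. Its frequencies $\le\lambda^{1/4}$ have type 1. The rest is a sum of terms $a_\pm(\xi,D)f^\pm_<$, with $a_\pm=O(|D|)$ and $f^\pm$ as in \eqref{free}. We remove them by taking
\[
S=S_0+i\sum_\pm\frac{a_\pm(\xi,D)}{\omega(\xi+D)-\omega(\xi)\mp|D|^{3/2}}\,f^\pm_<.
\]
These multipliers are $O(\lambda^{-1/2})$, so \eqref{S} still holds. By \eqref{free} the new error is $O(\lambda^{1/4-\rho})$ in $L^2L^2$, which is type 3.
\end{proof}

\subsection{Wave packets}
Fix a real function $a\in C_0^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and let $A(x)=\Lambda^{1/2}a(\Lambda x)$. Define
\[
\psi_{y,\xi}=A(x-y)e^{i\vartheta},\qquad\vartheta=\xi(x-y)+S(t,x,\xi),\qquad\tilde w(t,y,\xi)=\langle w(t),\psi_{y,\xi}(t)\rangle.
\]
Write $\|w\|_y^2=\Lambda\int_{|x-y|\le2/\Lambda}|w|^2dx$. If an amplitude $\mathfrak r(x,\xi)$ is bounded by $\mathfrak R(x)$, then
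\begin{equation}\label{bessel}
\int|\langle w,\mathfrak re^{i\vartheta}\rangle|^2d\xi\les\int|w|^2\mathfrak R^2dx.
\end{equation}
Indeed $|\pa_\xi S_x|\les\lambda^{-\rho}$. Inserting a smooth cut-off in $\xi$ and integrating by parts, the $TT^*$ kernel is at most $\mathfrak R(x)\mathfrak R(x')\lambda\langle\lambda(x-x')\rangle^{-2}$. In particular $\int|\tilde w|^2d\xi\les\|w\|_y^2$.

The \emph{rays} are the integral curves of
\[
\cX=\pa_t+\big(\omega'(\xi)+b(t,y)\big)\pa_y-\xi b_x(t,y)\pa_\xi.
\]
Their flow preserves $dy\,d\xi$. By \eqref{b}, $\xi$ changes by $O(\lambda^{1/2})$ along a ray, and the projection $y(t)$ belongs to $\Gamma_\lambda$.

\begin{lemm}\label{lem:var}
We have $\displaystyle\iiint\big|\cX|\tilde w|^2\big|\,d\xi\,dy\,dt\les\cN_1:=n\cN+\Lambda^{-\frac12}\cN^{\frac12}\|w\|_{L^2L^\infty}$.
\end{lemm}
\begin{proof}
Let $K$ be the kernel of $\omega(D)$, so that $\int|K(h)||h|^jdh\les\lambda^{3/2-j}$. In the convolution $K*\psi_{y,\xi}$ the range $|h|>1/\Lambda$ contributes a rapidly decaying term of size $O(\lambda^{-\infty})$, which we omit. Expanding $A(x-y-h)$ and $e^{i(S(x-h)-S(x))}$ to first order gives
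\[
e^{-i\vartheta}\omega(D)\psi_{y,\xi}=\omega(\xi)A-i\omega'(\xi)A'+iA\,\big(\omega(\xi+D)-\omega(\xi)\big)S+\mathfrak r_0.
\]
Here $\mathfrak r_0$ is supported in $|x-y|\le2/\Lambda$. It is bounded by $\Lambda^{1/2}\lambda^{-1/2}(\Lambda+\sup|S_x|)^2$, the supremum being over $|x-y|\le3/\Lambda$. Since $w$ is narrow, we may replace $|D|^{3/2}$ by $\omega(D)$ in $L$. Then
\[
\cX\tilde w=\langle Lw,\psi_{y,\xi}\rangle+\langle w,\mathfrak re^{i\vartheta}\rangle,
\]
where
\begin{align*}
\mathfrak r={}&iA\Big\{\omega-\xi\omega'+\cE+v'_<S_x+\xi\big(b(x)-b(y)-b_x(y)(x-y)\big)-\xi b_x(y)S_\xi\Big\}\\
&+(v_<(x)-b(y))A'+i\mathfrak r_0.
\end{align*}
Subtracting from the braces a real quantity independent of $x$ does not change $\cX|\tilde w|^2$. We subtract $\omega-\xi\omega'+\cE_2(y)-\xi b_x(y)\RE S_\xi(y)$. The amplitude is then bounded by $\Lambda^{1/2}(\mathfrak e(t,y)+|\cE_3(t,x)|)$. Here $\mathfrak e$ is the sum of $\int_{|x-y|\le1/\Lambda}|\pa_x\cE_2|$ and of the local suprema of
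\[
n,\quad|\cE_1|,\quad|v'_<S_x|,\quad\lambda^{-\frac12}|S_x|^2,\quad\lambda\Lambda^{-2}|b_{xx}|,\quad\Lambda|v_<-b|,\quad(1+\lambda^{1-\rho}\Lambda^{-1})|b_x|.
\]
By Proposition \ref{prop:phase}, $[\mathfrak e]\les n$. By \eqref{bessel}, the integral in the lemma is at most
\[
\iint\|w\|_y\big(\|Lw\|_y+\mathfrak e\|w\|_y+\|\cE_3w\|_y\big)\,dy\,dt.
\]
By \eqref{energy} and the definition of $Y_\lambda$, the first two terms are $O(\cN)$ and $O(n\cN)$. The third is $\les\|w\|_{L^\infty L^2}\|\cE_3\|_{L^2L^2}\|w\|_{L^2L^\infty}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:str}}
{\bf Step 1. Regions without conjugate points.} Let $f=n+n^{-1}\lambda^{1/2}|b_{xx}|$, so that $[f]\les n$, and let $\Psi=\Psi_f$. For a small absolute constant $\delta$ put
\[
\Omega_j=\{(t,y):j\delta\le\Psi(t,y)<(j+1)\delta\}.
\]
Suppose that an increasing curve of $\Gamma_\lambda$ joins two points of $\Omega_j$, at times $t$ and $t'$. Then $\int f\le\delta$ along it, and therefore
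\begin{equation}\label{noconj}
\lambda^{\frac12}|t-t'|\int|b_{xx}|\le\delta^2.
\end{equation}
The variations of a ray solve $\dot Y=\omega''\Xi+b_xY$ and $\dot\Xi=-b_x\Xi-\xi b_{xx}Y$. Start from $(Y,\Xi)=(0,1)$ at time $t$. By \eqref{noconj} and \eqref{b}, $\Xi$ stays close to $1$, so $|Y(t')|\sim\lambda^{-1/2}|t-t'|$.

The difference of two rays joining the same two points of $\Omega_j$ solves the same system, with coefficients averaged over their convex combinations. These curves have the same endpoints, so they satisfy \eqref{noconj}. Hence the two rays coincide. Consequently, if $(t,y)\in\Omega_j$ and $J$ is an interval, then
\begin{equation}\label{spread}
\big|\{\xi:\text{the ray through }(t,y,\xi)\text{ has }y(t')\in J,\ (t',y(t'))\in\Omega_j\}\big|\les\min\Big(\lambda,\frac{\lambda^{\frac12}|J|}{|t-t'|}\Big).
\end{equation}
Here and below we use only the rays on which $\xi$ takes a value in $J_0=[\lambda/3,3\lambda]$.

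{\bf Step 2. Amplitudes.} For a ray $\mathfrak z$, let $a_j(\mathfrak z)$ be the supremum of $|\tilde w|$ on the part of $\mathfrak z$ lying over $\Omega_j$. Choose $\chi\in C_0^\infty(-1,2)$, nonnegative and equal to $1$ on $[0,1]$. Then $a_j^2$ is bounded by the initial value plus the total variation of $\chi(\Psi/\delta-j)|\tilde w|^2$ along the ray. Summing in $j$,
\begin{equation}\label{aj}
\sum_j\int a_j^2\,d\mathfrak z\les\cN+\iiint\Big(|\cX\Psi|\,|\tilde w|^2+\big|\cX|\tilde w|^2\big|\Big)\les\cN_1,
\end{equation}
by \eqref{weight}, \eqref{energy} and Lemma \ref{lem:var}.

{\bf Step 3. Reconstruction.} Let $\chi_0(\xi)$ be a cut-off at scale $\lambda$, supported in $J_0$ and equal to $1$ on the spectrum of $w$. If $|x-y|\le1/(4\Lambda)$, then
\[
\frac1{2\pi\Lambda^{1/2}}\int\tilde w(t,y,\xi)e^{i\xi(x-y)+i\bar S(t,x,\xi)}\chi_0(\xi)\,d\xi=w(t,x)+O(\lambda^{-\rho})\|w(t)\|_{L^\infty}.
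\]
Indeed, by \eqref{S}, the presence of $S$ changes the kernel by $O(\lambda^{1-\rho}\langle\lambda(x-x')\rangle^{-2})$. We can therefore choose, measurably in $t$, intervals $J(t)$ of length $1/(2\Lambda)$ on which $\|w(t)\|_{L^\infty}\les\Lambda^{-1/2}\int_{J_0}|\tilde w(t,y,\xi)|\,d\xi$. Let $d\sigma=\Lambda\mathbf 1_{J(t)}(y)\,dy\,dt$, and define
\[
\mathcal T_ja(t,y)=\mathbf 1_{\Omega_j}(t,y)\int_{J_0}a(\text{ray through }(t,y,\xi))\,d\xi.
\]
Then $\|w\|^2_{L^2L^\infty}\les\Lambda^{-1}\sum_j\|\mathcal T_ja_j\|^2_{L^2(d\sigma)}$. By \eqref{spread},
\[
\mathcal T_j\mathcal T_j^*1\les\int_I\min\big(\Lambda\lambda,\lambda^{\frac12}|t-t'|^{-1}\big)dt'\les\lambda^{\frac12}\log\lambda.
\]
Schur's test and \eqref{aj} now give
\[
\|w\|^2_{L^2L^\infty}\les\Lambda^{-1}\lambda^{\frac12}(\log\lambda)\,\cN_1\les(\log\lambda)\big(\Lambda\cN+\Lambda^{\frac12}\cN^{\frac12}\|w\|_{L^2L^\infty}\big).
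\]
Since $\Lambda^{1/2}=\lambda^{m_*-1/4}$, the theorem follows.\qed

\section{Proof of Theorems \ref{thm:apriori} and \ref{thm:cauchy}}\label{sec:proof}
Choose $\rho\le s-1$, and $m<\frac34-\mu$ with $\mu$ as in Theorem \ref{thm:apriori}. Let $\cM_r(0)$ and $\mathcal Z_r(0)$ denote the corresponding Sobolev norms at time $0$.

{\bf Step 1. Estimates in arclength coordinates.} The functions $\zeta$ and $p$ are real. So Proposition \ref{prop:nf} and Theorem \ref{thm:str} give, for $\lambda\ge\lambda_0(\cM)$,
\begin{equation}\label{high}
\|(\zeta_\lambda,\lambda^{-\frac12}p_\lambda)\|_{X_\lambda}\le C\|(\zeta_\lambda,\lambda^{-\frac12}p_\lambda)(0)\|_{L^2}+\cF(\cM)\lambda^{-r-}\mathcal K_r.
\end{equation}
Use this for $\lambda>\lambda_1$, where $\lambda_1\ge\lambda_0$. For $\lambda\le\lambda_1$ use \eqref{low}, the time derivatives being bounded in $Z^{r-2}$ by \eqref{first} and \eqref{second}. The total error is at most $\cF(\cM)(\lambda_1^{0-}+T^{1/2}\lambda_1^C)\mathcal K_r$. Optimizing in $\lambda_1$, we obtain for some $\epsilon>0$
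\begin{equation}\label{linest}
\mathcal Z_r\le C\mathcal Z_r(0)+T^\epsilon\cF(\cM)(\mathcal Z_r+\cM_r\mathcal Z_\rho).
\end{equation}

Now apply \eqref{high} to the solution \eqref{dt}. By Lemma \ref{lem:rules}(i), $U^2-V^2\in X^{r-\frac12+}$. The same holds for $\tilde\eta$ by \eqref{low}, since $\tilde\eta_x=\sin\theta$ and $\tilde\eta_t=W\sin\theta+U\cos\theta\in L^\infty H^r$. Thus \eqref{high} controls $U$ and $\kappa$, and then $V$ by Corollary \ref{cor:DN}(a). Treating the low frequencies as before, we get
\begin{equation}\label{nonlinest}
\cM_r\le C\cM_r(0)+T^\epsilon\cF(\cM)\cM_r.
\end{equation}
Also $\|\theta(t)-\theta(0)\|_{L^\infty}\le T^\epsilon\cF(\cM)$, by interpolation.

The norms are subadditive when time intervals are joined. For a smooth solution, \eqref{low} then shows that a small increase of $T$ multiplies $\cM$ by at most a fixed constant. A continuity argument in \eqref{nonlinest} with $r=\rho$ therefore bounds $\cM$ on an interval $[0,T]$ that depends only on $\cM_\rho(0)$ and $\|\eta_x(0)\|_{L^\infty}$. For $r>\rho$, divide $[0,T]$ into subintervals on which the last term of \eqref{nonlinest} can be absorbed. This gives $\cM_r\les\cM_r(0)$. In the same way, \eqref{linest} gives
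\begin{equation}\label{linfinal}
\mathcal Z_r\les\mathcal Z_r(0)+\cM_r(0)\mathcal Z_\rho(0).
\end{equation}

{\bf Step 2. Return to $(\eta,\psi)$.} The change of variable to arclength has derivative $\sqrt{1+\eta_x^2}\in1+H^{r+\frac12}$. Composition with it, or with its inverse, is bounded with tame estimates on $H^a$ for $-\frac12\le a\le r+1$, and on $C_*^a$ for $0<a<r+1$. Together with Lemma \ref{lem:DN}, this gives $\cM_r(0)\le C_R\|u_0\|_{\cH^{r+1}}$. Conversely, $\cM_r$ controls $u$ in $L^\infty\cH^{r+1}$ and in $L^2(C_*^{r+\frac74-m}\times C_*^{r+\frac54-m})$. Taking $r=2$ shows that the smooth solution exists up to time $T$. Taking $r=\sigma-1$ proves Theorem \ref{thm:apriori}.

{\bf Step 3. Differences.} Join $u_0$ to $\tilde u_0$ by a segment, and differentiate the smooth solutions along it. Up to the change of variable,
\[
\zeta=\cos\theta\,\pa_\alpha\eta,\qquad p=\pa_\alpha\psi-V\sin\theta\,\pa_\alpha\eta.
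\]
This correspondence is an isomorphism of $\cH^{s-\frac32}$. Hence \eqref{linfinal} with $r=s-1$ gives \eqref{lip}.

{\bf Step 4. Rough data.} For $u_0\in\cH^s$, let $u^\lambda$ be the solution with datum $P_{\le\lambda}u_0$. Let $c_\lambda=\sum_\nu\min(\lambda/\nu,\nu/\lambda)^{1/2}\|P_\nu u_0\|_{\cH^s}$, which is square summable. Uniformly in time,
\[
\|u^\lambda\|_{\cH^{s+1}}\les\lambda c_\lambda,\qquad\|u^{2\lambda}-u^\lambda\|_{\cH^{s-\frac32}}\les\lambda^{-\frac32}c_\lambda.
\]
Hence $u^\lambda$ converges in $C(I;\cH^s)$, with an error $\les(\sum_{\nu\ge\lambda}c_\nu^2)^{1/2}$. The convergence is uniform on compact sets of data. Each map $u_0\mapsto u^\lambda$ is continuous by interpolation, so the limit is continuous too. By \eqref{lip} it extends the solution map for smooth data. Since $(\eta,\psi)\mapsto G(\eta)\psi$ is continuous from $\cH^s$ to $L^2$ \cite{CM}, the limit solves \eqref{ww}. This proves Theorem \ref{thm:cauchy}.\qed

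\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}
In this section $x$ is again the horizontal coordinate, and frequencies need not be dyadic. We write $\|\cdot\|$ for the norm of $\cH^{-\frac14}$.

\subsection{Stability of approximate solutions}
Assume that $R,T,C$ exist, with $T\le1$, and let $\mathcal S(t)$ be the flow. By reversibility the two estimates also hold for negative times. So, at smooth data in a smaller ball, both $d\mathcal S(t)$ and its inverse are uniformly bounded on $\cH^\sigma$. The flow preserves the symplectic form $\int d\eta\wedge d\psi$. By duality $d\mathcal S(t)$ is bounded on $\cH^{-\frac12-\sigma}$, and by interpolation on $\cH^{-\frac14}$.

Let $u(t)$ be any smooth curve in this ball, and let $\Res u$ be its residual in \eqref{ww}. Differentiating $\mathcal S(T-t)u(t)$ in $t$ gives the second of the two estimates
\begin{equation}\label{stab}
\|\mathcal S(T)u_0-\mathcal S(T)\tilde u_0\|\le C'\|u_0-\tilde u_0\|,\qquad\|u(T)-\mathcal S(T)u(0)\|\le C'\int_0^T\|\Res u\|\,dt.
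\end{equation}

Write \eqref{ww} as $u_t=\cL u+\sum_{d\ge2}F_d(u)$, with $F_d$ symmetric and $d$-linear. The operator $\cL$ has right-moving and left-moving modes, with frequency $\omega(\xi)=(g|\xi|+|\xi|^3)^{1/2}$. The first nonlinear terms are
\[
F_2=\Big(G_1\psi,\ \tfrac12(|D|\psi)^2-\tfrac12\psi_x^2\Big),\qquad F_3=\Big(G_2\psi,\ (G_1\psi+\eta_x\psi_x)|D|\psi-\tfrac12\pa_x\eta_x^3\Big),
\]
where
\[
G_1=-\pa_x\eta\pa_x-|D|\eta|D|,\qquad G_2=-\tfrac12|D|\,[[|D|,\eta],\eta]\,|D|.
\]
Both $G_1\psi$ and $G_2\psi$ vanish when $\psi$ has much higher frequency than $\eta$. The second component of $F_2$ couples only frequencies of the same sign.

For $p=1,2$ let $|u|_p=\|\xi\hat\eta\|_{L^p}+\||\xi|^{1/2}\hat\psi\|_{L^p}$. The map $\eta_x\mapsto G(\eta)$ is analytic near $0$, from $L^\infty$ to the bounded operators $\dot H^1\to L^2$ \cite{CM}. So the symbol of its Taylor term $G_j$ is at most $C^j$ times the product of the $j+1$ input frequencies. For inputs of frequency at most $\nu$, where $\nu\ge1$, Young's inequality gives
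\begin{equation}\label{multi}
|F_d|_p\le C^d\nu^{\frac32}|u_1|_p\prod_{j\ge2}|u_j|_1,\qquad\|F_d\|\le C^d\nu\,|u_1|_2\prod_{j\ge2}|u_j|_1.
\end{equation}
In the second bound, $\nu$ may be replaced by $\nu^{3/4}$ if $d=2$, or if the output frequency is $\sim\nu$.

\subsection{The waveguide}
Let $\lambda\to\infty$, and let $h=\lambda^{-\iota}$ with $\iota>0$ small. We write $\lessapprox$ for inequalities that hold up to a fixed power of $h^{-1}$. Put
\[
k=\lambda^{2m_*-\frac12},\qquad n=k^2\lambda^{-\frac12},\qquad\eps=\frac k{h\lambda},\qquad c=\omega'(\lambda),
\]
and define $\mu\sim\lambda^{4m_*/3}$ by $\omega(\mu+k)+\omega(\mu)=ck$.

Let $a$ solve $a_t=\cL a$ and consist of a right-moving train of wave number $\mu+k$ and a left-moving train of wave number $\mu$. Both have initial slope envelope $\eps\chi(x/\lambda^{1/2})$, where $\chi\in C_0^\infty$ equals $1$ on $[-4,4]$. For $|x|\le2\lambda^{1/2}$ and $t\le1$ we have, up to $O(\lambda^{-\infty})$,
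\[
\pa_x\eta_a=\eps\cos\big((\mu+k)x-\omega(\mu+k)t\big)+\eps\cos\big(\mu x+\omega(\mu)t\big).
\]
In this region the low frequency part of $-\frac34\lambda^{3/2}(\pa_x\eta_a)^2$ is
\[
\mathcal V=-\tfrac34nh^{-2}\big(1+\cos k(x-ct)\big).
\]
In the variable $y=h^{-1/2}k(x-ct)$,
\[
-\tfrac38\lambda^{-\frac12}\pa_x^2+\mathcal V=\frac{3n}{8h}\Big(\mathcal P-\frac4h\Big),\qquad\mathcal P=-\pa_y^2+\frac2h\big(1-\cos h^{\frac12}y\big).
\]
Expand $\mathcal P$ in powers of $h$. The operator $-\pa_y^2+y^2-1$ is invertible on Schwartz functions orthogonal to $e^{-y^2/2}$. Solving order by order, we find real Schwartz functions $A_0=e^{-y^2/2}+O(h)$ and $A_1=O(1)$, and real numbers $E=1+O(h)$ and $\gamma=2^{-1/2}+O(h)$, such that
\[
(\mathcal P-E)A_0=O(\lambda^{-1}),\qquad(\mathcal P-E)A_1=A_0^3-\gamma A_0+O(\lambda^{-1}).
\]
For fixed $\alpha>0$, the function
\[
A=\lambda^{-\frac34}\exp\Big(-i\frac{3n}{8h}\Big(E-\frac4h\Big)t+i\frac{\gamma\alpha^2}{16}t\Big)\Big(\alpha A_0+\frac{h\alpha^3}{6n}A_1\Big)
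\]
then solves, with an error in $L^2$ that is $o(\|A\|_{L^2})$,
\begin{equation}\label{nls}
i(A_t+cA_x)=-\tfrac38\lambda^{-\frac12}A_{xx}+\mathcal VA-\tfrac1{16}\lambda^{\frac32}|A|^2A.
\end{equation}
Let $e$ be the right-moving packet with $\pa_x\eta_e=\RE(Ae^{i(\lambda x-\omega(\lambda)t)})$. At a cost $O(\lambda^{-\infty})$, we cut off the spectra of the envelopes of $a$ and $e$ at $h^{-1}\lambda^{-1/2}$ and $h^{-1}k$. Let $\mathfrak n$ be the norm $\|\cdot\|$ of the packet with envelope $\lambda^{-3/4}A_0$, so that $\mathfrak n\sim\lambda^{-3/4}|e|_2$.

The relation $16s_*^2=31$ gives
\[
\|a\|_{\cH^s}\les h^{-1}\mu^{s-s_*},\qquad\|e\|_{\cH^s}\les\lambda^{s-s_*}.
\]
Both tend to $0$ if $\iota$ is small. Up to powers of $h$, our quantities are the following powers of $\lambda$, rounded to three decimals:
\[
\begin{array}{c|c|c|c|c|c}
k&\mu&\eps,\ |a|_1&|a|_2&|e|_1&\mathfrak n\\\hline
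0.284&0.523&-0.716&-0.466&-0.750&-1.642
\end{array}
\]

\subsection{The residual}
\begin{prop}\label{prop:app}
For each fixed $\alpha$ there is a smooth curve $u^\alpha$ such that, uniformly on $[0,T]$,
\[
\|u^\alpha\|_{\cH^s}=o(1),\qquad\|u^\alpha-\underline u-e\|=o(\mathfrak n),\qquad\|\Res u^\alpha\|=o(\mathfrak n),
\]
where $\underline u$ does not depend on $\alpha$.
\end{prop}
\begin{proof}
{\bf Step 1. The quadratic terms.} For $z$ with frequencies $\sim\mu$ or $\sim\lambda$, define the symmetric multiplier $B$ by
\[
2B(z,\cL z)-\cL B(z,z)=P_{>1}F_2(z,z).
\]
At these frequencies \eqref{nonres} holds for $\omega$. With $\nu$ the larger input frequency, the symbol of $F_2$ then gives
\begin{equation}\label{Bbound}
|B(z,z')|_p\les\lambda^{\frac14}|z|_1|z'|_p,\qquad\|B(z,z')\|\les\lambda^{\frac14}\nu^{-\frac34}|z|_1|z'|_2.
\end{equation}
The factor $\lambda^{1/4}$ bounds $(\lambda/\mu)^{1/2}$. For inputs of comparable frequencies and output frequency $\xi$, it can be replaced by $|\xi|/\nu$ in the first bound and by $1$ in the second.

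Let $\cC(z)=2F_2(z,B(z,z))+F_3(z)$. If $u=z+B(z,z)$ and $f=z_t-\cL z$, then
\begin{equation}\label{res}
\Res u=f-\cC(z)-P_1F_2(z,z)+2B(z,f)-F_2(B,B)-\big(F_3(u)-F_3(z)\big)-\sum_{d\ge4}F_d(u).
\end{equation}

{\bf Step 2. The cubic terms.} We claim that
\begin{equation}\label{cubic}
\cC(a+e)=(e_t-\cL e)+\cC(a)+f_1+o(\mathfrak n).
\end{equation}
Here $f_1$ collects the terms of output frequency $\sim\lambda$ whose time frequency is at distance $\gtrsim\mu\lambda^{1/2}$ from that of their mode. These are the terms near $\pm2\lambda$ and $\pm3\lambda$, the terms near $\pm\lambda\pm2\mu$, and the left-moving terms near $\pm\lambda$. Three kinds of terms remain.

\emph{Terms $aae$, right-moving, in which the two factors $a$ have total frequency $O(k)$.} We compute modulo errors $\lessapprox\lambda\mu^{1/2}\eps^2\,\mathfrak n\lessapprox\lambda^{-0.17}\mathfrak n$. The term $F_2(e,B(a,a))$ is such an error. So are all terms of $F_3(a,a,e)$ that involve $\psi_a$. Up to relative errors $O(\mu/\lambda)$,
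\[
2F_2(a,e)=-(\pa_x\psi_a)\,\pa_xe+(|D|\psi_a)\,|D|(-\eta_e,\psi_e),
\]
and the last term reverses the direction of propagation. Hence $2B(a,e)=-c^{-1}\psi_a\pa_xe$, up to an error $\lessapprox\eps|e|_p$. The right-moving part of $4F_2(a,B(a,e))$ is therefore $(2c)^{-1}\pa_x(\psi_a^2)\,\pa_x^2e$. As $\psi_a^2$ is taken at frequency $O(k)$ and $k/\mu\sim(\mu/\lambda)^{1/2}$, this is again an error. Only the curvature term $(0,-\frac32(\pa_x\eta_a)^2\pa_x^2\eta_e)$ is left. Its right-moving part contributes $-i\mathcal VA$ to $A_t$.

\emph{Terms $eee$, right-moving, near $\pm\lambda$.} The low frequency part of $B(e,e)$ gains a factor $\lessapprox k/\lambda$ and can be dropped. In the rest we may freeze the symbol at the carrier frequency and set $g=0$. By scaling, it suffices to take $z=(\cos x,\sin x)$. Then $B(z,z)=-\frac14(\cos2x,\sin2x)$, and the first harmonic of $\cC(z)$ is $(0,\frac18\cos x)$. This is the Stokes correction. It contributes $\frac i{16}\lambda^{3/2}|A|^2A$ to $A_t$.

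\emph{Terms $aee$ with output frequency $\sim\mu$.} These are $\lessapprox\mu^{1/4}\lambda^{1/2}\eps|e|_1|e|_2\lessapprox\lambda^{-0.08}\mathfrak n$, for the following reasons. In $F_2(a,B(e,e))$ all frequencies are $\les\mu$. In $F_2(e,B(a,e))$ the second component has no such output, and the first carries a derivative on the output. For $F_3$ the bound is direct, except for the term $(\pa_x\eta_a)(\pa_x\psi_e)|D|\psi_e$. This term does not contribute, because $(\pa_x\psi_e)|D|\psi_e$ has no low frequencies.

By \eqref{nls} and $\lambda^{-3/2}k^3\le\lambda^{-0.6}$, the first two kinds add up to $e_t-\cL e+o(\mathfrak n)$. This proves \eqref{cubic}.

{\bf Step 3. The remaining terms.} Let $a'$ and $e'$ solve $(\pa_t-\cL)a'=\cC(a)$ and $(\pa_t-\cL)e'=f_1$ with zero data. Each Fourier mode of $a$ and $e$ is a sum of exact exponentials in time. So \eqref{multi}, \eqref{Bbound} and direct integration give
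\[
|a'|_p\lessapprox\mu^{\frac32}\eps^2|a|_p\lessapprox\lambda^{-0.64}|a|_p,\qquad|e'|_p\lessapprox\frac{\lambda^{7/4}\eps^2}{\mu\lambda^{1/2}}|e|_p\lessapprox\lambda^{-0.64}|e|_p.
\]
Take $z=a+a'+e+e'$ and $u^\alpha=z+B(z,z)$. Let $\underline u$ be the same expression with $z=a+a'$. The first two assertions follow from \eqref{Bbound}.

By \eqref{cubic}, $f-\cC(z)=\cC(a+e)-\cC(z)+o(\mathfrak n)$. We estimate this difference, and the terms of degree at least four in \eqref{res}, by \eqref{multi} and \eqref{Bbound}. The terms that contain a packet factor are
\[
\lessapprox(\lambda^2\eps^2\lambda^{-0.64}+\lambda^2\eps^3)\,\mathfrak n\lessapprox\lambda^{-0.07}\mathfrak n.
\]
The others are $\lessapprox\mu\eps^2(\lambda^{-0.64}+\eps)|a|_2\lessapprox\lambda^{-2}$. Finally, $P_1F_2(z,z)$ has only a first component, which carries a derivative on the output. Its packet part is $\lessapprox\lambda^{-1/2}\mathfrak n$. Its other part has frequency $\lessapprox\lambda^{-1/2}$, so it is $\lessapprox\lambda^{-1/2}\mu^{-1/2}\eps|a|_2\lessapprox\lambda^{-1.9}$. All these terms are $o(\mathfrak n)$ if $\iota$ is small.
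\end{proof}

To conclude, take $\alpha_1=\alpha$ and $\alpha_2=(\alpha^2+16\sqrt2\,\pi/T)^{1/2}$. The two packets are in phase at time $0$, and asymptotically in opposite phase at time $T$. By Proposition \ref{prop:app},
\[
\|u^{\alpha_2}(0)-u^{\alpha_1}(0)\|=(\alpha_2-\alpha_1+o(1))\mathfrak n,\qquad\|u^{\alpha_2}(T)-u^{\alpha_1}(T)\|=(\alpha_2+\alpha_1+o(1))\mathfrak n.
\]
Letting $\lambda\to\infty$ in \eqref{stab} gives $\alpha_1+\alpha_2\le C'(\alpha_2-\alpha_1)$. This is false for large $\alpha$, and Theorem \ref{thm:sharp} is proved.\qed

\appendix
\section{Appendix: Proof of Lemma \ref{lem:DN}}
The conformal map sends $z(x)$ to a real point $h(x)$ with $h'=e^\tau$. Hence $Nf=\frac1\pi\pa_x\int\log|h(x)-h(x')|f'(x')\,dx'$. With $x_t=x+t(x'-x)$, the kernel of $R$ is therefore
\begin{equation}\label{kernel}
K[\tau]=-\frac1\pi\pa_x\pa_{x'}\log\int_0^1e^{\tau(x_t)}dt=\frac1{\pi(x-x')^2}\bigg(1-\frac{e^{\tau(x)+\tau(x')}}{\big(\int_0^1e^{\tau(x_t)}dt\big)^2}\bigg).
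\end{equation}
The part linear in $\tau$ is $R_1(\tau)f=\pa_x[\pa_x^{-1}\tau,H]\pa_xf$, which has the stated symbol. Its size follows by a homogeneous dyadic decomposition in $\xi$ and $\xi'$.

Let $\tilde\tau=\tau_{\le\nu/2}+t'\tau_\nu$, and define $R_{2,\nu}$ by the kernel
\[
K_\nu=\int_0^1\big(dK[\tilde\tau]-dK[0]\big)\tau_\nu\,dt'.
\]
By telescoping, $R=R_1(\tau)+\sum_\nu R_{2,\nu}$. The differential $dK[\tilde\tau]$ does not change when a constant is added to $\tilde\tau$. The function $\tilde\tau$ is bounded, its oscillation on $[x,x']$ is $\les|x-x'|^\beta\|\tau\|_{C^\beta}$, and $\nu^{-j}|\pa^j\tilde\tau|\les\min(1,\nu^{-\beta}\|\tau\|_{C^\beta})$ for $j\ge1$. Use the first form of \eqref{kernel} when $|x-x'|\le1/\nu$, and the second otherwise. For derivatives of any order $j$ we obtain
\[
|(\pa^jK_\nu)(x,x+y)|\les\|\tau\|_{C^\beta}\,\nu^{2+j-\beta}\langle\nu y\rangle^{\beta-2}\int|\tau_\nu(x+y')|\,d\pi(y'),
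\]
where $\pi$ is a probability measure depending only on $y$, $\nu$ and $j$.

If $\lambda>\nu$ or $\mu>\nu$, integration by parts in $x$ or in $x'$ gains any power of $\nu/\lambda$ or $\nu/\mu$. By the first form of \eqref{kernel}, $K_\nu$ and its derivatives have zero integral in each variable. If $\min(\lambda,\mu)<\nu$, we may therefore replace $f_\mu$, or the kernel of $P_\lambda$, by its increment between $x$ and $x'$. This gains the factor $\min(1,\min(\lambda,\mu)|y|)$. For $\ell\le\nu$,
\[
\int\nu^{2-\beta}\langle\nu y\rangle^{\beta-2}\min(1,\ell|y|)\,dy\les\ell^{1-\beta}.
\]
Thus $|P_\lambda R_{2,\nu}f_\mu|$ is bounded pointwise by a superposition of products of translates of $|\tau_\nu|$ and $|f_\mu|$, with the total mass stated in the lemma. The estimates follow by taking the norm in $E$.\qed

\end{document}
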